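\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title[Small deviations for Gaussian chaos]
{Small deviations for Gaussian chaos of every order and applications to
iterated stochastic integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the small deviation rate of a Hilbert space valued decoupled
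Gaussian chaos of any order from its kernel. The rate is the number of products
of lower-order kernels needed to approximate the kernel. This holds up to
constants for regularly varying rates of non-zero index, and up to logarithms
for all kernels and for H\"older processes in the uniform norm. We apply the
result to multiple Wiener--It\^o integrals and to iterated integrals of
infinite-dimensional Brownian motions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.intro}

This paper concerns the probability that a Gaussian chaos of arbitrary order
falls in a small ball. For order one there is a general theory, which expresses
this probability through metric entropy and finite-rank approximation
\cite{KuelbsLi1993,LiLinde1999}. For higher orders the upper tail is understood
through the work of Borell (see \cite{Ledoux}) and Lata{\l}a \cite{Latala}, but
the lower tail has had no comparable description.

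Dobbs and Melcher \cite{DM} drew attention to this gap, and treated the
second-order integrals $\int_0^t\omega(W_s,dW_s)$ with $\omega$ antisymmetric
and $W$ an infinite-dimensional Brownian motion. Such an integral is a Brownian
motion run by an independent clock, and the clock is the squared norm of a
Gaussian vector. From order three on, the clock is the squared norm of a
non-Gaussian chaos, so one has to face the general problem.

We show that in every order the small ball rate is governed by one
deterministic quantity, the approximate partition rank of the kernel.
Informally, the cheapest way to make a chaos small is to approximate it by a
short sum of products and to make one factor of each product small.

\subsection{Statement of main results}

We begin with decoupled chaos, for which the answer is most complete.

\begin{notation}\label{n.main}
Let $n\ge1$ and $[n]=\{1,\dots,n\}$. Let $H_1,\dots,H_n$ and $E$ be real
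separable Hilbert spaces, and put $H_S=\bigotimes_{i\in S}H_i$. Tensors and
matrices carry the Hilbert--Schmidt norm $\|\cdot\|$. Let $g_1,\dots,g_n$ be
independent isonormal processes on $H_1,\dots,H_n$, identified with their
coordinates in orthonormal bases. The decoupled chaos with kernel
$T\in H_{[n]}\otimes E$ is
\begin{equation}\label{e.X}
X=T(g_1,\dots,g_n)=\sum_{i_1,\dots,i_n}T_{i_1\dots i_n}\,
g_{1,i_1}\cdots g_{n,i_n},\qquad T_{i_1\dots i_n}\in E.
\end{equation}
Its small ball function is
\[ \phi_T(\eps)=\phi_X(\eps):=-\log\P(\|X\|\le\eps). \]
A kernel has partition rank at most $r$ if it can be written as
\begin{equation}\label{e.prank}
\sum_{j=1}^r u_j\otimes v_j,\qquad \emptyset\ne S_j\subseteq[n],\quad
u_j\in H_{S_j},\quad v_j\in H_{[n]\setminus S_j}\otimes E.
\end{equation}
We write $R_T(\eps)$ for the least partition rank of a kernel $T'$ with
$\|T-T'\|\le\eps$.
\end{notation}

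For $n=1$, $R_T(\eps)$ is the number of Karhunen--Lo\`eve terms needed for mean
square accuracy $\eps$. Our first theorem makes no assumption on the kernel or
the radius, and its constant does not depend on any dimension.

\begin{theorem}\label{t.main}
For each $n$ there is $C<\infty$ such that, for every $T$ and every $\eps>0$,
with $\ell=\log(2+\|T\|/\eps)$,
\[ \frac{R_T(2\eps)}{C\,\ell^{\,3^n}}-1\ \le\ \phi_T(\eps)\ \le\
1+C\,\ell\,R_T(\eps/3). \]
\end{theorem}

The left inequality is the heart of the paper. It says that a chaos which is
small with probability $e^{-\tau}$ is close to a sum of products whose number
is \emph{linear} in $\tau$. A single normal variable shows that some logarithm
is needed in Theorem \ref{t.main}. For the rates usually met in the study of
stochastic processes, however, all logarithms disappear. Write $a\preceq b$ if
$\limsup_{\eps\downarrow0}a(\eps)/b(\eps)<\infty$, and $a\asymp b$ if
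$a\preceq b\preceq a$.

\begin{theorem}\label{t.order}
Let $\nu(\eps)=\eps^{-\alpha}|\log\eps|^{\beta}$ with $\alpha>0$ and
$\beta\in\R$, or let $\nu$ be any positive function which is regularly varying
at $0$ with index $-\alpha<0$. Then for every $n$ and every $T$,
\[ \phi_T\preceq\nu\iff R_T\preceq\nu,\qquad\text{and}\qquad
\phi_T\asymp\nu\iff R_T\asymp\nu. \]
\end{theorem}

Next consider a real process $X_t=T_t(g_1,\dots,g_n)$, $t\in[0,1]^d$, with
$T_t\in H_{[n]}$. Let $R^\infty(\eps)$ be the least $r$ for which there are sets
$S_j$ and kernels $u_j\in H_{S_j}$, not depending on $t$, such that each $T_t$
is within $\eps$ of some sum $\sum_{j\le r}u_j\otimes v_j(t)$ as in
\eqref{e.prank}.

\begin{theorem}\label{t.sup}
Suppose that $t\mapsto T_t$ is H\"older continuous and not identically zero,
and take the continuous version of $X$. There is $C<\infty$ such that, for all
small $\eps$,
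\[ \frac{R^\infty(4\eps)}{C|\log\eps|^{3^n+1}}
\le-\log\P\Big(\sup_t|X_t|\le\eps\Big)
\le C|\log\eps|\,R^\infty\big(\eps|\log\eps|^{-n}\big). \]
In particular, the middle term is $\eps^{-\alpha+o(1)}$ if and only if
$R^\infty(\eps)=\eps^{-\alpha+o(1)}$.
\end{theorem}

For a chaos that is not decoupled, a ball centered at the origin may miss the
support. For example, if $\xi,\eta$ are independent standard normals, the
second-order chaos $(\xi^2-1,\eta^2-1,\xi\eta)$ never has norm less than $1/2$.
Our description persists once lower-order terms are allowed.

\begin{theorem}\label{t.wiener}
Let $F=I_n(f)$ be the multiple Wiener--It\^o integral of a kernel
$f\in H^{\otimes n}\otimes E$ which is symmetric in its first $n$ slots. Put
\[ \phi^*_F(\eps):=-\log\sup_Q\P(\|F+Q\|\le\eps), \]
where $Q$ ranges over sums of $E$-valued chaoses of orders $0,\dots,n-1$. Then
\begin{equation}\label{e.compare}
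2^{-n}\phi_f(2^{n/2}\eps)\le\phi^*_F(\eps)\le\phi_f(n^{-n/2}\eps).
\end{equation}
Hence $\phi_F^*\asymp\nu$ if and only if $R_f\asymp\nu$, and likewise for
$\preceq$, for $\nu$ as in Theorem \ref{t.order}. When $n=2$ all of this remains
true with the supremum restricted to constants $Q\in E$.
\end{theorem}

Thus the upper bound on the probability holds for every element of Wiener
chaos. In order two it gives the logarithmic order of the L\'evy concentration
function.

Finally we return to stochastic integrals. Let $q\ge2$ and let $W^1,\dots,W^q$
be independent Brownian motions on an abstract Wiener space with
Cameron--Martin space $\mathcal H$. Put $\Sigma_t=\{0<s_1<\dots<s_q<t\}$. For
$f\in L^2(\Sigma_1;\mathcal H^{\otimes q})$ consider
\begin{equation}\label{e.Z}
Z(t)=\int_{\Sigma_t}\big\langle f(s_1,\dots,s_q),\,
dW^1_{s_1}\otimes\dots\otimes dW^q_{s_q}\big\rangle .
\end{equation}
Extended by zero, $f$ is a kernel as in Notation \ref{n.main}, with $n=q-1$ and
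$H_i=E=L^2([0,1];\mathcal H)$.

\begin{theorem}\label{t.Z}
For $0<p<2$,
\[ -\log\P\Big(\sup_{0\le t\le1}|Z(t)|\le\eps\Big)\asymp\eps^{-p}
\iff R_f(\eps)\asymp\eps^{-2p/(2-p)}, \]
and likewise for $\preceq$. Suppose further that $f$ is a non-zero constant
$\omega\in\mathcal H^{\otimes q}$ on the simplex, so that $Z(t)$ is defined for
all $t\ge0$. Then
\[ \lambda(\omega):=-\lim_{\eps\downarrow0}\eps^{2/q}
\log\P\Big(\sup_{0\le t\le1}|Z(t)|\le\eps\Big) \]
exists in $(0,\infty]$. It is finite if and only if
$R_f(\eps)\preceq\eps^{-2/(q-1)}$, and in that case
\[ \liminf_{t\to\infty}\Big(\frac{\log\log t}{t}\Big)^{q/2}
\sup_{0\le s\le t}|Z(s)|=\lambda(\omega)^{q/2}\quad\text{a.s.} \]
\end{theorem}

Example \ref{ex.coord} shows that $\lambda(\omega)$ is finite when the
coordinates of $\omega$ lie in $\ell^{2/q}$, and that the exponent $2/q$ cannot
be raised.

\subsection{Discussion}

For $n=1$, Theorem \ref{t.order} belongs to the classical theory; see Li and
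Linde \cite{LiLinde1999} for the link with finite-rank approximation and
\cite{NP} for exact asymptotics in Hilbert norms. Mourtada \cite{Mourtada} has
recently characterized Gaussian small ball probabilities for all norms with no
regularity assumption. The data used in those works do not suffice for $n\ge2$.
If $G$ is a centered Gaussian vector and $\xi$ an independent standard normal,
then $\xi G$ has the same covariance as $G$, and its kernel maps the product of
the unit balls onto the Cameron--Martin ball of $G$. Yet
$\P(\|\xi G\|\le\eps)\ge c\eps$ for small $\eps$, whatever $G$ is.

Exponential estimates for higher-order chaos have been obtained for particular
processes, such as L\'evy's area and its relatives
\cite{Remillard,KuelbsLi2005,DM,CG}. The general results known to us are on the
scale of powers of $\eps$. They include the inequality of Carbery and Wright
\cite{CW} and the negative moment bounds of Herry, Malicet and Poly \cite{HMP}.

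The closest precursor of Theorem \ref{t.main} is due to Kane
\cite[Section 3.2]{Kane}. He shows that if the gradient of a normalized
Gaussian polynomial is smaller than $\eps$ with probability more than $\eps^N$,
then the top-degree part is within $O(\eps^{1-c})$ of that of a sum of
boundedly many products. The bound does not depend on $\eps$, so his result is
not contained in ours. It is controlled only by an iterated exponential in the
parameters, however, and in small deviation problems $N$ grows like a power of
$1/\eps$. Linear dependence on the log-probability is what identifies the rate.

Partition rank was introduced by Naslund \cite{Naslund}. Over a finite field,
the negative logarithm of the probability that a multilinear map vanishes is
the analytic rank of Gowers and Wolf \cite{GW}. The comparison of the two ranks
goes back to Green and Tao \cite{GT}; linear bounds are given in \cite{CM} for
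large fields and in \cite{CY} for all finite fields. Theorem \ref{t.main} is a
Gaussian and metric counterpart. Our kernels typically have infinite rank, and
the issue is to control a Hilbert--Schmidt error uniformly in the dimension. We
use none of the algebraic results.

Several ideas in the proofs are borrowed. Splitting a polynomial repeatedly
until its factors are pseudorandom is the scheme of the regularity lemmas in
\cite{GT,Kane,DS}; see also \cite{Jones}. Measuring pseudorandomness by
contractions comes from the fourth moment theorem \cite{NualartPeccati}. Lemma
\ref{l.diff} is the familiar Cauchy--Schwarz decoupling (as in \cite{CTV}), and
monotonicity under restriction and subadditivity have finite field versions in
\cite{Lovett}. Bounding a small ball probability from below through finite-rank
approximation follows \cite{LiLinde1999}. The main new step is Proposition
\ref{p.regular}. There we restrict the Gaussian variables, one after another,
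to random subspaces on which all the factors vanish, and show that the
remainder of the kernel survives with exponentially high probability.

We do not know the best power of $\ell$ in Theorem \ref{t.main}. We do not treat
general Banach norms, and for undecoupled chaos we do not determine the
probability of a ball with prescribed center.

Section \ref{s.SB} contains the proofs of Theorems \ref{t.main}, \ref{t.order}
and \ref{t.sup}. In Section \ref{s.app} we prove Theorem \ref{t.wiener}
(Subsection \ref{ss.comp}) and Theorem \ref{t.Z} (Subsection \ref{ss.Z}).

\section{Small deviation estimates}\label{s.SB}

We prove the upper bound on the probability first and the lower bound second,
and then combine them. Until the proof of Theorem \ref{t.sup}, $C$ denotes a
constant depending only on $n$. We use three standard facts; see
\cite{Bogachev,Janson}.
\begin{itemize}
\item[(G1)] (Anderson's inequality.) If $\xi$ is a centered Gaussian vector,
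$\zeta$ is independent of $\xi$, and $A$ is symmetric and convex, then
$\P(\xi+\zeta\in A)\le\P(\xi\in A)$. In particular, if $g$ is standard Gaussian
on a Euclidean space, $p$ is a seminorm and $\|B\|_\op\le1$, then $p(Bg)$ is
stochastically smaller than $p(g)$.
\item[(G2)] If $\Psi$ is $L$-Lipschitz, then
$\operatorname{Var}\Psi(g)\le L^2$ and
$\P(\Psi(g)-\E\Psi(g)\ge Lu)\le e^{-u^2/2}$ for $u>0$.
\item[(G3)] A real chaos $\xi$ of order $n$ satisfies
$\|\xi\|_{L^p}\le(p-1)^{n/2}\|\xi\|_{L^2}$ for $p\ge2$.
\end{itemize}

Let $X^N$ be the part of \eqref{e.X} in which all indices are at most $N$. We
sometimes let $E$ be a separable Banach space, and then require that $X^N\to X$
in $L^1$; in \eqref{e.prank} the $v_j$ are then kernels of $E$-valued chaoses.
Truncation does not increase partition rank. By (G1), applied to one variable
at a time, and the portmanteau theorem,
\begin{equation}\label{e.trunc}
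\E\|X^N\|\le\E\|X\|\qquad\text{and}\qquad
\P(\|X^N\|\le\eps)\downarrow\P(\|X\|\le\eps).
\end{equation}

For the upper bound we work with finite-dimensional Euclidean spaces. A
\emph{contraction} is now a matrix of operator norm at most one. For a matrix
$M$, let $\pi M$ be obtained by replacing each singular value $s$ by
$\min(s,1)$. Then $\pi M=Mc$ for a symmetric contraction $c$. The matrix $\pi M$
is the contraction nearest to $M$, so $\pi$ is $1$-Lipschitz. Similarly,
$(\pi M)^*\pi M$ is the point nearest to $M^*M$ in the convex set of symmetric
matrices $B\le I$. This set contains every orthogonal projection $J$, and
$(s-1)_+\le(s^2-1)_+$, so
\begin{equation}\label{e.clip}
\|M-\pi M\|\le\|M^*M-J\|,\qquad \|(\pi M)^*\pi M-J\|\le\|M^*M-J\|.
\end{equation}
We also use that
\begin{equation}\label{e.gram}
\|M^*M-N^*N\|\le2\|M-N\|\quad\text{for contractions $M$ and $N$.}
\end{equation}

\begin{notation}\label{n.system}
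Let $\cS$ be the family of non-empty subsets of $[n]$. Put $H_{n+1}=E$ and
$*=[n+1]$, so that $T\in H_*$. A \emph{system} is a family of tensors
\[ G_S\in H_S\otimes K_S,\qquad S\in\cS\cup\{*\}, \]
where the $K_S$ are Euclidean spaces, possibly zero, and $K_*=\R$. For
$A\in\cS$ with $A\subseteq S$, let $G_S^A$ be $G_S$ viewed as a linear map
$H_{S\setminus A}\otimes K_S\to H_A$; we write $G_A$ for $G_A^A$. Placing these
matrices side by side gives
\[ L_A(G)=[\,G_S^A\,]_{S\supseteq A}:\
\bigoplus_{S\supseteq A}H_{S\setminus A}\otimes K_S\to H_A, \]
where $S=*$ is included. Let $J_A$ be the orthogonal projection of the domain
onto the summand $K_A$. The \emph{defect} of $G$ is
\[ \Delta(G)=\max_{A\in\cS}\ \min_M
\big(\|L_A(G)-M\|+\|M^*M-J_A\|\big). \]
Finally, put
$\mathcal I(G)=\sum_{S\in\cS}\ran(G_S)\otimes H_{*\setminus S}\subseteq H_*$.
For $n=0$ we set $\Delta(G)=0$ and $\mathcal I(G)=\{0\}$.
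\end{notation}

The columns of the $G_S$, $S\in\cS$, play the role of the factors $u_j$ in
\eqref{e.prank}, and $G_*$ is the remainder. Every element of $\mathcal I(G)$
has partition rank at most $\sum_{S\in\cS}\dim K_S$. A small defect means that
the columns of $G_A$ are nearly orthonormal, and that the tensors of higher
order are nearly orthogonal to them and thinly spread over $H_A$.

The defect is $1$-Lipschitz for the norm $\|G\|=(\sum_S\|G_S\|^2)^{1/2}$. By
\eqref{e.clip}, for each $A$ there is a \emph{contraction} $M_A$ with
\begin{equation}\label{e.MA}
\|L_A(G)-M_A\|\le\Delta(G),\qquad\|M_A^*M_A-J_A\|\le\Delta(G).
\end{equation}

Inserting $x\in H_1$ into the first slot produces a system $G(x)$ over
$H_2,\dots,H_n,E$. Its remainder is $G_*(x)$, and for non-empty
$S\subseteq\{2,\dots,n\}$,
\[ G(x)_S=[\,G_S\ \ G_{S\cup\{1\}}(x)\,]:\ K_S\oplus K_{S\cup\{1\}}\to H_S. \]

\begin{lemma}\label{l.step}
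If $g$ is standard Gaussian on $H_1$, then $\E\Delta(G(g))\le C\Delta(G)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(G)$. Fix a non-empty $A\subseteq\{2,\dots,n\}$, let
$A'=A\cup\{1\}$, and let $\mathcal K$ be the domain of $L_{A'}(G)$. The domain
of $L_A(G)$ is $\mathcal K_0\oplus(H_1\otimes\mathcal K)$, where $\mathcal K_0$
collects the summands with $1\notin S$. In an orthonormal basis of $H_1$ we may
therefore write $L_A(G)=[L_0\ L_1\ \cdots\ L_d]$, with $L_a:\mathcal K\to H_A$
for $a\ge1$. Then $L_{A'}(G)$ is the block column with entries $L_1,\dots,L_d$,
and
\[ L_A(G(x))=\Big[\,L_0\ \ \sum_{a\ge1}x_aL_a\,\Big]. \]
The projection attached to $A$ in the new system is $J'=J_0\oplus J_{A'}$, where
$J_0=J_A|_{\mathcal K_0}$.

Write $M_A=[M_0\ M_1\ \cdots\ M_d]$, and let $N$ be the block column with
entries $M_1,\dots,M_d$. By \eqref{e.MA}, $\|N-M_{A'}\|\le2\Delta$. Write
$\pi N=Nc$. Since $M_{A'}$ is a contraction, both $\|N-Nc\|$ and
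$\|Nc-M_{A'}\|$ are at most $2\Delta$. By \eqref{e.gram} and \eqref{e.MA},
\[ \|cN^*Nc-J_{A'}\|\le5\Delta . \]
Put $M(x)=[\,M_0\ \ \sum_{a\ge1}x_aM_ac\,]$. Then
\[ \E\|L_A(G(g))-M(g)\|^2=\|L_0-M_0\|^2+\|L_{A'}(G)-Nc\|^2\le10\Delta^2 . \]
The four blocks of $M(g)^*M(g)-J'$ are $M_0^*M_0-J_0$, the matrix
$\sum_{a\ge1}g_aM_0^*M_ac$ and its adjoint, and
\[ (cN^*Nc-J_{A'})+\sum_{a,b\ge1}(g_ag_b-\delta_{ab})\,cM_a^*M_bc . \]
For any matrices $B_{ab}$ one has
$\E\|\sum(g_ag_b-\delta_{ab})B_{ab}\|^2\le2\sum\|B_{ab}\|^2$. Also, the blocks
of $M_A^*M_A-J_A$ are $M_0^*M_0-J_0$ and the $M_a^*M_b$ with $(a,b)\ne(0,0)$.
Hence
\[ \E\|M(g)^*M(g)-J'\|^2\le25\Delta^2+2\|M_A^*M_A-J_A\|^2\le27\Delta^2 . \]
Bounding the maximum over $A$ by the sum finishes the proof.
\end{proof}

The next lemma shows that the linear factors can be set to zero with little
effect on the other tensors, however many such factors there are.

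\begin{lemma}\label{l.proj}
Write $L_{\{1\}}(G)=[\,G_{\{1\}}\ \ N\,]$. There is an orthogonal projection $P$
of $H_1$ such that
\[ PG_{\{1\}}=0,\qquad\|PN\|_\op\le2,\qquad\|(I-P)N\|\le8\Delta(G). \]
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(G)$ and $M_{\{1\}}=[\,U\ \ V\,]$. Then $U$ and $V$ are
contractions, and each of $\|U-G_{\{1\}}\|$, $\|V-N\|$, $\|U^*U-I\|$ and
$\|U^*V\|$ is at most $\Delta$.

Let $\Pi$ be the projection onto $\ran G_{\{1\}}$, and let $U_1=\Pi U$. Then
$\|U-U_1\|=\|(I-\Pi)(U-G_{\{1\}})\|\le\Delta$, so that
$\|U_1^*U_1-I\|\le3\Delta$ and $\|U_1^*V\|\le2\Delta$. The matrices $U_1U_1^*$
and $U_1^*U_1$ have the same non-zero eigenvalues, and
$\rank\Pi\le\dim K_{\{1\}}$. Therefore
$\|U_1U_1^*-\Pi\|\le\|U_1^*U_1-I\|\le3\Delta$. This gives $\|\Pi V\|\le5\Delta$
and $\|\Pi N\|\le6\Delta$.

The matrix $(I-\Pi)N$ is within $\Delta$ of a contraction, so its singular
values satisfy $\sum_{s>2}s^2\le4\sum(s-1)_+^2\le4\Delta^2$. Let $\Pi'$ project
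onto the span of its left singular vectors with $s>2$. Then $\Pi'\Pi=0$ and
$\|\Pi'N\|\le2\Delta$, and $P=I-\Pi-\Pi'$ has the stated properties.
\end{proof}

\begin{prop}\label{p.regular}
For each $n\ge0$ there is $a_n<\infty$ with the following property. If $G$ is a
system, $T-G_*\in\mathcal I(G)$ and $u\ge\max(1,\Delta(G))$, then
\[ \P\big(\|T(g_1,\dots,g_n)\|<\|G_*\|-a_nu\big)\le2n\,e^{-u^2/2}. \]
\end{prop}

\begin{proof}
For $n=0$ we have $T=G_*$ and take $a_0=0$. Let $n\ge1$, take $P$ and $N$ from
Lemma \ref{l.proj}, and put $x=Pg_1$. By (G1), conditionally on
$g_2,\dots,g_n$, it is enough to prove the bound for $T(x,g_2,\dots,g_n)$.

Since $x\perp\ran G_{\{1\}}$, inserting $x$ annihilates the summand $S=\{1\}$ of
$\mathcal I(G)$. It maps every other summand into $\mathcal I(G(x))$. Hence
\begin{equation}\label{e.member}
T(x)-G_*(x)\in\mathcal I(G(x)).
\end{equation}

For $y,z\in H_1$ we have $\|G(y)-G(z)\|=\|N^*(y-z)\|$. Thus $\Delta(G(x))$ and
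$\|G_*(x)\|$ are $2$-Lipschitz functions of $g_1$. By Lemmas \ref{l.step} and
\ref{l.proj},
\begin{gather*}
\E\Delta(G(x))\le\E\Delta(G(g_1))+\|(I-P)N\|\le Cu,\\
\big(\E\|G_*(x)\|^2\big)^{1/2}=\|PG_*^{\{1\}}\|\ge\|G_*\|-8u .
\end{gather*}
The variance bound in (G2) gives $\E\|G_*(x)\|\ge\|G_*\|-10u$. By the tail bound
in (G2), outside an event of probability at most $2e^{-u^2/2}$,
\[ \Delta(G(x))\le u':=(C+2)u\qquad\text{and}\qquad
\|G_*(x)\|\ge\|G_*\|-12u . \]
For such $x$, \eqref{e.member} allows us to apply the induction hypothesis to
$T(x)$, $G(x)$ and $u'$. The result follows with $a_n=12+(C+2)a_{n-1}$.
\end{proof}

We now construct a system of small defect for an arbitrary kernel. It is
essential that the bound in (ii) does not involve the parameter $D$.

\begin{lemma}\label{l.reg}
Let $\|T\|\le1$ and $0<\eps\le1$, and let $\tau$ and $D$ be positive integers.
There are $Y\in H_*$, $\theta>0$ and a system $G$ with $G_*=\theta Y$ such that
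\begin{itemize}
\item[(i)] $T-Y\in\mathcal I(G)$ and
$\sum_{S\in\cS}\dim K_S\le C_{n,D}\,\tau\log^{3^n}(2+1/\eps)$;
\item[(ii)] $\Delta(G)\le2^{n+2}\sqrt\tau$;
\item[(iii)] $\theta\ge\sqrt{D\tau}/(\|Y\|+2^n\eps)$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $D_{n+1}=D$ and, for $k=n+1,\dots,1$,
\[ m_k=\big\lceil2^nD_k^2\log(1+D_k^3\eps^{-2})\big\rceil,\qquad
D_{k-1}=D_k(1+m_k),\qquad\eta_k^2=\frac{\eps^2}{D_k^2\tau}. \]
By induction, $D_k\le C_{n,D}\log^{d_k}(2+1/\eps)$, where $d_{n+1}=0$ and
$d_{k-1}=3d_k+1$. In particular $d_k\le3^n$ for $k\ge1$.

\emph{Moves.} We maintain a decomposition $T=T_*+\sum_{S\in\cS}T_S$ in $H_*$,
starting from $T_*=T$ and $T_S=0$. For $S\in\cS$ we view $T_S$ as a map
$H_{*\setminus S}\to H_S$, and define
\[ \hat T_S=T_S(\eta_{|S|}^2I+T_S^*T_S)^{-1/2},\qquad
p_S=\log\det(I+\eta_{|S|}^{-2}T_S^*T_S). \]
For the remainder we define
\[ \theta^2=\frac{D\tau}{\eps^2+\|T_*\|^2},\qquad\hat T_*=\theta T_*,\qquad
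p_*=D\tau\log(1+\eps^{-2}\|T_*\|^2). \]
Let $S\in\cS\cup\{*\}$ and $A\in\cS$ with $A\subsetneq S$. Call an orthogonal
projection $\Pi$ of $H_A$ \emph{admissible} for $(S,A)$ if
\[ \ran T_A\subseteq\ran\Pi\qquad\text{and}\qquad
\rank\Pi\le\rank T_A+D_{|S|}\tau. \]
We let $\Pi$ act on the factor $H_A$ of any tensor. If $\Pi$ is admissible and
$\|\Pi\hat T_S\|^2>\tau$, we may make a \emph{move from $S$}: we subtract
$\Pi T_S$ from $T_S$ and add it to $T_A$. The \emph{level} of this move is
$|S|$.

A move increases neither the norm of $T_S$ nor, for $S\in\cS$, its rank. It
increases $\|T_A\|$ by at most $\|T_S\|$, and $\rank T_A$ by at most
$D_{|S|}\tau$. It lowers $p_S$ by at least $\|\Pi\hat T_S\|^2>\tau$. For
$S\in\cS$ this last claim is the concavity inequality
\[ \log\det(B-B')\le\log\det B-\tr(B^{-1}B') \]
with $B=\eta_{|S|}^2I+T_S^*T_S$ and $B'=T_S^*\Pi T_S$. For $S=*$ it is the
scalar version of the same inequality.

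\emph{Counting moves.} We claim that any sequence of moves contains at most
$m_k$ moves of level $k$, and that throughout the sequence
\begin{equation}\label{e.size}
\|T_S\|\le D_{|S|}\quad(S\in\cS\cup\{*\}),\qquad
\rank T_S\le D_{|S|}\tau\quad(S\in\cS).
\end{equation}
Use downward induction on $k$, and let $|S|=k$. The tensor $T_*$ receives
nothing, so $\|T_*\|\le1$. Any other $T_S$ starts at zero and receives only from
moves of level $j>k$. Since $\sum_{j>k}m_jD_j=D_k-D$, this proves
\eqref{e.size} for $S$. By concavity of the logarithm it follows that
\[ 0\le p_S\le D_k\tau\log(1+D_k^3\eps^{-2}). \]
There are fewer than $D_k$ moves of level above $k$, and they cut the sequence
into at most $D_k$ stretches. Within one stretch $T_S$ is changed only by moves
from $S$, so there are at most $D_k\log(1+D_k^3\eps^{-2})$ of these. Summing
over the stretches, and over the at most $2^n$ sets $S$, proves the claim.

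We can therefore make moves until none is possible. Fix the final decomposition
and the corresponding $\theta$.

\emph{The system.} For $S\in\cS$, let $K_S\subseteq H_S$ be spanned by the left
singular vectors of $T_S$ with singular value at least $\eta_{|S|}$, and let
$G_S:K_S\to H_S$ be the inclusion. Then $G_SG_S^*\le2\hat T_S\hat T_S^*$. For
the moment put $G_*=\hat T_*$. For all $S\in\cS\cup\{*\}$ and all admissible
$\Pi$,
\begin{equation}\label{e.terminal}
\|G_S\|^2\le D_{|S|}\tau\qquad\text{and}\qquad\|\Pi G_S\|^2\le2\tau .
\end{equation}

Fix $A\in\cS$ and let $\Pi_0$ project onto $\ran T_A$. For $S\supsetneq A$, let
$\Pi_S$ project onto the span of $\ran T_A$ and the $D_{|S|}\tau$ leading left
singular vectors of $(I-\Pi_0)G_S^A$ (all those with non-zero singular value, if
there are fewer). This projection is admissible. Put $B_S=(I-\Pi_S)G_S^A$. By
\eqref{e.terminal}, $\|G_S^A-B_S\|^2\le2\tau$. The squares of the removed
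singular values also sum to at most $2\tau$, so
$\|B_S\|_\op^2\le2/D_{|S|}$. Consequently
\[ \|B_SB_S^*\|^2\le\|B_S\|_\op^2\|B_S\|^2\le2\tau . \]
Let $B=[B_S]_{S\supsetneq A}$ and $M=[\,G_A\ \ B\,]$. Since $G_A^*G_A=I$ and
$G_A^*B=0$,
\[ \|M^*M-J_A\|=\|B^*B\|=\Big\|\sum_{S\supsetneq A}B_SB_S^*\Big\|
\le2^n\sqrt{2\tau}. \]
Also $\|L_A(G)-M\|\le2^n\sqrt{2\tau}$. So this provisional system has defect at
most $2^{n+1}\sqrt{2\tau}$.

Finally, put $Y=T_*+\sum_{S\in\cS}(I-G_SG_S^*)T_S$, and replace $G_*$ by
$\theta Y$. Then (i) holds by \eqref{e.size}. Each term of the sum has squared
norm at most $\eta_{|S|}^2D_{|S|}\tau\le\eps^2/D$, so
$\|Y-T_*\|\le(2^n-1)\eps/\sqrt D$. This gives (iii). As
$\theta\le\sqrt{D\tau}/\eps$, the replacement changes the defect by at most
$2^n\sqrt\tau$, which gives (ii).
\end{proof}

\begin{prop}\label{p.upper}
For every $T$ as in Notation \ref{n.main} and every $\eps>0$,
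\[ R_T(2\eps)\le C\,(1+\phi_T(\eps))\log^{3^n}(2+\|T\|/\eps). \]
\end{prop}

\begin{proof}
We may assume that $\|T\|=1$, $\eps\le1$ and $\phi_T(\eps)<\infty$. Let
$\tau=\lfloor\phi_T(\eps)\rfloor+1$. Project the $H_i$ and $E$ onto
finite-dimensional subspaces, so large that $T$ moves by at most $\eps/2$, and
call the new kernel $T'$. By \eqref{e.trunc},
$\P(\|T'(g_1,\dots,g_n)\|\le\eps)\ge e^{-\tau}$.

Apply Lemma \ref{l.reg} to $T'$, and then Proposition \ref{p.regular} to
$\theta T'$ with $u=2^{n+2}\sqrt\tau$. Since $2ne^{-u^2/2}<e^{-\tau}$, we must
have $\theta\eps\ge\theta\|Y\|-a_nu$. By (iii),
\[ \|Y\|\le\eps+2^{n+2}a_nD^{-1/2}(\|Y\|+2^n\eps). \]
Choose $D$, depending only on $n$, so large that this forces
$\|Y\|\le3\eps/2$. Then $T'-Y$ is within $2\eps$ of $T$, and (i) bounds its
partition rank.
\end{proof}

We turn to the lower bound on the probability. The terms of \eqref{e.prank} may
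be far larger than their sum, so we need an argument that does not see their
size.

\begin{prop}\label{p.lower}
Let $X=X_1+\dots+X_m+Y$ be a sum of decoupled chaoses in $g_1,\dots,g_n$, with
values in a separable Banach space. Suppose that $X_j$ has partition rank at
most $r_j$. Then for all $\delta_1,\dots,\delta_m>0$,
\[ \phi_X\Big(2\E\|Y\|+2n\sum_j\delta_j\E\|X_j\|\Big)
\le\log2+\frac12\sum_jr_j\log(1+\delta_j^{-2}). \]
\end{prop}

\begin{proof}
By \eqref{e.trunc} we may take the $H_i$ finite-dimensional and regard each
chaos as a multilinear map. If $V$ is such a map, and $A_k$ is a contraction
depending measurably on $g_1,\dots,g_{k-1}$, then
\begin{equation}\label{e.adapted}
\E\|V(A_1g_1,\dots,A_ng_n)\|\le\E\|V(g_1,\dots,g_n)\| .
\end{equation}
Indeed, (G1) lets us replace $A_n$, then $A_{n-1}$, and so on, by the identity.

Fix a representation \eqref{e.prank} of each $X_j$. We define $x_k$ and $y_{jk}$
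in $H_k$ recursively in $k$. Each factor $u\in H_S$ of $X_j$ with $\max S=k$
becomes a vector of $H_k$ when the $y_{ji}$, $i\in S\setminus\{k\}$, are
inserted into its other slots. Let $\Pi_{jk}$ project onto the span of these
vectors, and put
\[ B_k=\Big(I+\sum_j\delta_j^{-2}\Pi_{jk}\Big)^{-1/2},\qquad x_k=B_kg_k,\qquad
y_{jk}=(I-\Pi_{jk})x_k . \]
Every factor $u$ of $X_j$ vanishes at $(y_{j1},\dots,y_{jn})$, and hence so does
$X_j$. Telescoping gives
\[ X_j(x)=\sum_{k=1}^n
X_j(y_{j1},\dots,y_{j,k-1},\Pi_{jk}x_k,x_{k+1},\dots,x_n). \]
Since $\|B_k\|_\op\le1$ and $\|\Pi_{jk}B_k\|_\op\le\delta_j$, inequality
\eqref{e.adapted} yields
\[ \E\|X(x)\|\le a:=\E\|Y\|+n\sum_j\delta_j\E\|X_j\|. \]
Thus $\P(\|X(x)\|\le2a)\ge1/2$.

Each $B_k$ is a function of $x_1,\dots,x_{k-1}$. So the law of $x$ has density
\[ \prod_k\det(B_k^{-1})\exp\big(-\tfrac12\langle(B_k^{-2}-I)x_k,x_k\rangle\big)
\le\prod_j(1+\delta_j^{-2})^{r_j/2} \]
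with respect to the law of $(g_1,\dots,g_n)$. Here we used
$\sum_k\rank\Pi_{jk}\le r_j$, and $\det(I+A+A')\le\det(I+A)\det(I+A')$ for
$A,A'\ge0$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The left inequality is Proposition \ref{p.upper}. For the right one, apply
Proposition \ref{p.lower} with $m=1$, letting the kernel of $X_1$ attain
$R_T(\eps/3)$ and $\delta_1=\eps/(6n(\|T\|+\eps))$.
\end{proof}

To remove the logarithms, we apply Proposition \ref{p.upper} to the error left
by a coarser approximation of $T$. For this we need to add chaoses.

\begin{lemma}\label{l.diff}
Let $X$ and $X'$ be decoupled chaoses in $g=(g_1,\dots,g_n)$.
\begin{itemize}
\item[(i)] If $\Phi=X+\sum_{i=1}^n\Phi_i$, where $\Phi_i$ is a function of $g$
not depending on $g_i$, then
$\P(\|\Phi\|\le\eps)^{2^n}\le\P(\|X\|\le2^{n/2}\eps)$.
\item[(ii)] $\phi_{X+X'}(2^{n+1}\eps)\le2^n(\phi_X(\eps)+\phi_{X'}(\eps))$.
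\end{itemize}
\end{lemma}

\begin{proof}
(i) Take independent copies $g_i^0,g_i^1$ of each $g_i$, and write
$g^\sigma=(g_1^{\sigma_1},\dots,g_n^{\sigma_n})$ for $\sigma\in\{0,1\}^n$. Apply
the Cauchy--Schwarz inequality once for each variable. This shows that, with
probability at least $\P(\|\Phi\|\le\eps)^{2^n}$, we have
$\|\Phi(g^\sigma)\|\le\eps$ for all $\sigma$. On this event
\[ \sum_\sigma(-1)^{\sigma_1+\dots+\sigma_n}\Phi(g^\sigma)
=X(g_1^0-g_1^1,\dots,g_n^0-g_n^1) \]
has norm at most $2^n\eps$. The right side has the law of $2^{n/2}X$.

(ii) Let $h$ be an independent copy of $g$. The vectors $X((g+h)/\sqrt2)$ and
$X'((g-h)/\sqrt2)$ are independent. So their sum has norm at most $2\eps$ with
probability at least $e^{-\phi_X(\eps)-\phi_{X'}(\eps)}$. Given $h$, the sum is
$2^{-n/2}(X+X')(g)$ plus terms that each omit some $g_i$. Now apply (i)
conditionally on $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.order}]
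Since $\nu(c\eps)\asymp\nu(\eps)$ for each $c>0$, we may assume $\|T\|\le1$. By
monotonicity it suffices to consider dyadic radii. Put $r_j=R_T(2^{-j})$, and
let $T_j$ attain this rank, with $T_0=0$. Then $T_j-T_{j-1}$ has partition rank
at most $2r_j$ and norm at most $3\cdot2^{-j}$. Apply Proposition \ref{p.lower}
to these differences with $\delta_j=4^{j-k}/(12n)$, first with no remainder and
then with remainder $T-T_k$. For $0\le i\le k$ we get
\begin{align}
\phi_{T_i}(2^{-k})&\le1+C\sum_{j=1}^{i}(k-j+1)r_j,\label{e.Ti}\\
\phi_T(2^{2-k})&\le1+C\sum_{j=1}^{k}(k-j+1)r_j.\label{e.I}
\end{align}

Let $1\le l\le k$ and $Y=T-T_{k-l}$, so that $\|Y\|\le2^{l-k}$. Put $b=3^n$. By
Proposition \ref{p.upper} and Lemma \ref{l.diff}(ii),
\begin{align*}
r_k-r_{k-l}\le R_Y(2^{-k})&\le Cl^b\big(1+\phi_Y(2^{-k-1})\big)\\
&\le Cl^b\big(1+\phi_T(2^{-k-n-2})+\phi_{T_{k-l}}(2^{-k-n-2})\big).
\end{align*}
Using \eqref{e.Ti} with $k+n+2$ in place of $k$, we obtain
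\begin{equation}\label{e.II}
r_k\le Cl^b\Big(1+\phi_T(2^{-k-n-2})+\sum_{j=1}^{k-l}(k-j+1)r_j\Big).
\end{equation}

Let $\nu_j=\nu(2^{-j})$ for $j\ge1$, and for $l\ge0$ let
\[ \gamma_l=\sup_k\ \sum_{j=1}^{k-l}(k-j+1)\frac{\nu_j}{\nu_k}. \]
Since $\nu_{j+1}/\nu_j\to2^\alpha>1$, the numbers $\gamma_l$ are finite and decay
exponentially in $l$.

If $r_j\le A\nu_j$ for all $j$, then \eqref{e.I} gives $\phi_T\preceq\nu$.
Conversely, suppose that $\phi_T\preceq\nu$, and fix $l$ with
$Cl^b\gamma_l\le1/2$. By \eqref{e.II} there is $A'<\infty$ such that
\[ \frac{r_k}{\nu_k}\le A'+\frac12\max_{1\le j<k}\frac{r_j}{\nu_j}
\qquad\text{for all }k>l. \]
Hence $r_k/\nu_k$ is bounded. This proves the first equivalence.

For the second we may therefore assume that $r_j\le A\nu_j$ for all $j$. For
fixed $l$ and $k\to\infty$, \eqref{e.I} and \eqref{e.II} give
\begin{align*}
\frac{\phi_T(2^{2-k})}{\nu_k}&\le Cl^2\,\frac{r_k}{\nu_k}+CA\gamma_l+o(1),\\
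\frac{r_k}{\nu_k}&\le Cl^b\,\frac{\phi_T(2^{-k-n-2})}{\nu_k}+CAl^b\gamma_l+o(1).
\end{align*}
Taking $l$ large shows that if one of $\phi_T/\nu$ and $R_T/\nu$ has positive
lower limit, then so does the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sup}]
Here constants may depend on the process. By (G3) and Kolmogorov's criterion,
some H\"older norm of $X$ is integrable. By martingale convergence, $X$ is then
a decoupled chaos with values in $C([0,1]^d)$. Choose a cubic grid $\Gamma$ with
$|\Gamma|\le\eps^{-C}$, so fine that every $T_t$ is within $\eps$ of some $T_s$
with $s\in\Gamma$, and that the piecewise multilinear interpolation $\tilde X$
of $X|_\Gamma$ satisfies $\E\|X-\tilde X\|_\infty\le\eps/8$. Let $\phi(\eps)$ be
the middle term in the theorem. For small $\eps$ it is bounded away from zero,
and $R^\infty(\eps)\ge1$.

For non-empty $\Gamma'\subseteq\Gamma$, give $(X_t)_{t\in\Gamma'}$ the Hilbert
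norm $(|\Gamma'|^{-1}\sum_{t\in\Gamma'}X_t^2)^{1/2}$, which is at most
$\|X\|_\infty$. Proposition \ref{p.upper} provides at most
$C\phi(\eps)|\log\eps|^{3^n}$ factors $u_j$, and kernels $v_j(t)$, such that
\[ \frac1{|\Gamma'|}\sum_{t\in\Gamma'}
\Big\|T_t-\sum_ju_j\otimes v_j(t)\Big\|^2\le4\eps^2 . \]
The error is at most $3\eps$ for at least half of the points of $\Gamma'$. Start
with $\Gamma'=\Gamma$, remove those points, and repeat. After at most
$1+\log_2|\Gamma|$ rounds no point is left. Pooling all the factors gives
$R^\infty(4\eps)\le C\phi(\eps)|\log\eps|^{3^n+1}$.

For the other inequality let $\eta=\eps|\log\eps|^{-n}$ and $r=R^\infty(\eta)$.
For $t\in\Gamma$ choose $\sum_{j\le r}u_j\otimes v_j(t)$ within $\eta$ of $T_t$,
and interpolate the $v_j$. This defines a chaos $X'$ in $C([0,1]^d)$ of
partition rank at most $r$. By (G3) with $p=2+\log|\Gamma|$,
\[ \E\|\tilde X-X'\|_\infty=\E\max_{t\in\Gamma}|X_t-X'_t|
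\le C\eta|\log\eps|^{n/2}\le\eps/8 \]
for small $\eps$. Apply Proposition \ref{p.lower} with $m=1$, $X_1=X'$ and
$\delta_1$ a small multiple of $\eps$.
\end{proof}

\section{Applications to Wiener chaos}\label{s.app}

We first compare a general element of Wiener chaos with its decoupled version.
We then treat the integrals \eqref{e.Z} by applying Theorem \ref{t.order} to
their quadratic variation.

\subsection{A comparison theorem}\label{ss.comp}

Let $g$ be isonormal on $H$. We normalize $I_n$ so that, for a unit vector $h$,
$I_n(h^{\otimes n})$ is the monic Hermite polynomial of degree $n$ in $g(h)$.
Recall that a chaos over several independent Gaussian processes splits
orthogonally according to its degree in each of them \cite{Janson}.

\begin{proof}[Proof of Theorem \ref{t.wiener}]
Let $g_1,\dots,g_n$ be independent isonormal processes on $H$. Realize $g$ as
$n^{-1/2}\sum_ig_i$, and let $X=f(g_1,\dots,g_n)$.

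Split $F+Q$ according to its degrees in $g_1,\dots,g_n$. The total degree is at
most $n$, so every component omits some $g_i$, except the one of degree
$(1,\dots,1)$. That component is $n!\,n^{-n/2}X$. Since $n!\ge n^{n/2}$, Lemma
\ref{l.diff}(i) gives the left inequality of \eqref{e.compare}.

Next, the family $\xi=(g_i-n^{-1/2}g)_{i\le n}$ is independent of $g$. Split $X$
according to its degrees in $g$ and $\xi$. The component of degree $n$ in $g$ is
$\E[X\mid g]=n^{-n/2}F$. Hence $n^{n/2}X=F+Q_\xi$, where for almost every $\xi$
the term $Q_\xi$ is a sum of chaoses in $g$ of orders less than $n$.
Conditioning on $\xi$ gives
\[ \P(\|X\|\le n^{-n/2}\eps)\le\sup_Q\P(\|F+Q\|\le\eps), \]
which is the right inequality.

If $n=2$ and $g'$ is an independent copy of $g$, then
\[ F(g)-F(g')=2f\Big(\frac{g+g'}{\sqrt2},\frac{g-g'}{\sqrt2}\Big) \]
has the law of $2X$. Conditioning on $g'$ gives
$\P(\|X\|\le\eps/2)\le\sup_{y\in E}\P(\|F-y\|\le\eps)$, so constants suffice. The
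remaining assertions follow from Theorem \ref{t.order}.
\end{proof}

\subsection{Small deviations for iterated integrals}\label{ss.Z}

Let $H=L^2([0,1];\mathcal H)$ and $g_i(h)=\int_0^1\langle h_s,dW^i_s\rangle$. The
process \eqref{e.Z} is $Z(t)=\int_0^t\langle X_s,dW^q_s\rangle$, where $X_s$ is
the iterated It\^o integral of $f(\,\cdot\,,s)$ against $W^1,\dots,W^{q-1}$. As an
element of $H$,
\[ X=f(g_1,\dots,g_{q-1}). \]
Indeed, both sides are isometric in $f$, and they agree on elementary tensors
whose factors have ordered disjoint supports.

Given $W^1,\dots,W^{q-1}$, the process $Z$ is a Brownian motion run by the clock
$\langle Z\rangle_t=\int_0^t\|X_s\|_{\mathcal H}^2\,ds$. We condition on the
clock, as in \cite{DM}. For a standard Brownian motion $B$, the probability
$\P(\sup_{[0,1]}|B|\le\eps)$ lies between $2/\pi$ and $4/\pi$ times
$e^{-\pi^2/(8\eps^2)}$ \cite{Chung}. Therefore
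\begin{equation}\label{e.clock}
-\log\P\Big(\sup_{0\le t\le1}|Z(t)|\le\eps\Big)
=\Lambda\Big(\frac{\pi^2}{8\eps^2}\Big)+O(1),\qquad
\Lambda(z):=-\log\E e^{-z\|X\|^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.Z}]
Splitting the expectation according to whether $\|X\|\le\delta$ gives
\[ \min\{\phi_f(\delta),z\delta^2\}-\log2\le\Lambda(z)
\le\phi_f(\delta)+z\delta^2 . \]
Let $\alpha=2p/(2-p)$ and $z=A\delta^{-2-\alpha}$, so that
$z\delta^2=A\delta^{-\alpha}$ and $z^{p/2}=A^{p/2}\delta^{-\alpha}$. With $A=1$,
an upper or lower bound of order $\delta^{-\alpha}$ for $\phi_f$ gives the same
kind of bound of order $z^{p/2}$ for $\Lambda$. Since $p/2<1$, the converse
follows by taking $A$ large for upper bounds and $A$ small for lower bounds. The
first assertion now follows from \eqref{e.clock} and Theorem \ref{t.order}.

Suppose that $f=\omega$ on the simplex, and put
$a(t)=-\log\E e^{-\langle Z\rangle_t}$. By scaling, $a(t)=\Lambda(t^q)$, which is
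positive for $t>0$. Fix $s>0$ and split the integral defining $X_{s+u}$ according
to whether $s_1>s$. This gives $X_{s+u}=X'_u+\Psi_u$. Here $X'$ is a copy of $X$
built from the increments after time $s$, and $\Psi$ does not depend on the
increments of $W^1$ after time $s$. Conditionally on everything except the
latter increments, $X'$ is centered Gaussian. So (G1) gives
\[ \E e^{-\langle Z\rangle_{s+t}}
\le\E\Big[e^{-\langle Z\rangle_s}
\exp\Big(-\int_0^t\|X'_u\|_{\mathcal H}^2\,du\Big)\Big]=e^{-a(s)-a(t)} . \]
Thus $a$ is non-negative and superadditive, and
$a(t)/t\to\kappa(\omega):=\sup_{t>0}a(t)/t\in(0,\infty]$ as $t\to\infty$. By
\eqref{e.clock}, the limit $\lambda(\omega)$ exists and equals
$(\pi^2/8)^{1/q}\kappa(\omega)$. The criterion for finiteness is the first
assertion with $p=2/q$.

The law of the iterated logarithm follows by the usual Borel--Cantelli argument.
Let $\lambda=\lambda(\omega)<\infty$, $h(t)=(t/\log\log t)^{q/2}$ and
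$M(t)=\sup_{s\le t}|Z(s)|$. By scaling, for $c>0$,
\begin{equation}\label{e.BC}
\P(M(t)\le c\,h(t))=(\log t)^{-\lambda c^{-2/q}+o(1)}.
\end{equation}
If $c<\lambda^{q/2}$, this is summable along $t=\rho^k$ for every $\rho>1$. Since
$M$ is non-decreasing, letting $\rho\downarrow1$ gives $\liminf M/h\ge c$ a.s.

If $c>\lambda^{q/2}$, choose $\delta>0$ with $(1+\delta)\lambda c^{-2/q}<1$, and
put $t_k=\exp(k^{1+\delta})$. Let $Z_k$ be the part of \eqref{e.Z} in which
$s_1>t_{k-1}$. The events $\{\sup_{t\le t_k}|Z_k(t)|\le c\,h(t_k)\}$ are
independent, and their probabilities are at least those in \eqref{e.BC} with
$t=t_k$. So infinitely many of them occur a.s. By Doob's inequality,
\[ \E\sup_{t\le t_k}|Z(t)-Z_k(t)|^2
\le\frac{4\|\omega\|^2}{q!}\big(t_k^q-(t_k-t_{k-1})^q\big)
\le4\|\omega\|^2\,t_{k-1}t_k^{q-1}. \]
After division by $h(t_k)^2$ this is summable. Hence
$\sup_{t\le t_k}|Z(t)-Z_k(t)|=o(h(t_k))$ a.s., and $\liminf M/h\le c$ a.s.
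\end{proof}

We close by checking the finiteness criterion in terms of the coordinates of
$\omega$.

\begin{example}\label{ex.coord}
Let $\omega=\sum_jc_j\omega_j$, where the $\omega_j$ are orthonormal elementary
tensors, for instance those of a product basis. If $\sum_j|c_j|^{2/q}<\infty$,
then $\lambda(\omega)<\infty$.

To see this, cut $[0,1]$ into $m$ equal intervals $I_i$ with right endpoints
$i/m$. Sorting by the last variable that lies in the same interval as $s_1$, we
have almost everywhere
\[ 1_{\Sigma_1}=\sum_{i=1}^m1_{\Sigma_1\cap I_i^q}
+\sum_{i=1}^m\sum_{k=1}^{q-1}1_{\{s_1<\dots<s_k\text{ in }I_i\}}\,
1_{\{i/m<s_{k+1}<\dots<s_q\}}. \]
The double sum has partition rank at most $qm$, and the first sum has squared
norm $m^{1-q}/q!$. Given $N\ge1$, use this approximation for
$c_j\omega_j1_{\Sigma_1}$ with $m=\lfloor N|c_j|^{2/q}\rfloor$, and discard the
term if $m=0$. The errors are orthogonal, and the $j$th has squared norm at most
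$2^qN^{1-q}|c_j|^{2/q}$. The total rank is at most $qN\sum_j|c_j|^{2/q}$. Hence
$R_f(\eps)\preceq\eps^{-2/(q-1)}$, and Theorem \ref{t.Z} applies.

The exponent $2/q$ is sharp. Let $\omega=\sum_jc_je_j^{\otimes q}$ with $\{e_j\}$
orthonormal, and let $\bar a$ be the function $a$ for $e_1^{\otimes q}$. By
independence, $a(t)=\sum_j\bar a(|c_j|^{2/q}t)$. Fatou's lemma and the bound
$\bar a(t)\le\kappa(e_1^{\otimes q})\,t$ then give
\[ \lambda(\omega)=\lambda(e_1^{\otimes q})\sum_j|c_j|^{2/q}. \]
\end{example}

\begin{remark}
For $q=2$ and $\omega$ antisymmetric and continuous on the Wiener space, the
representation theorem in \cite[Section 3.1]{DM} shows that \eqref{e.Z} has the
law of the process $\int_0^t\omega(W_s,dW_s)$ studied there. The Cameron--Martin
formula gives $\bar a(t)=\frac12\log\cosh(\sqrt2\,t)$, so
$\lambda(e_1^{\otimes2})=\pi/4$. This agrees with the factor $\pi/4$ found in
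\cite{DM}.
\end{remark}

\end{document}
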